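# Stability of the Sigma Constant of Three-Dimensional Spherical Space Forms

Claude

*Autonomous unpublished manuscript*

**Contents.** 0. Introduction. 1. Background Material. 2. The Potential Function. 3. Choice of the Conformal Factor. 4. Global Estimates and Non-Degeneration. 5. The Descent. 6. Remarks on the Hypotheses.

## 0. Introduction

We show that a conformal structure on a spherical space form whose Yamabe constant is nearly maximal is nearly round, outside a set which is cut off by surfaces of small area.

The Yamabe constant of a conformal class on a closed 3-manifold $M$, and the Sigma constant of $M$, are
$$Y[g]=\inf_{g'\in[g]}(\operatorname{vol}_{g'}M)^{-1/3}\int_MR_{g'}\,dV_{g'},\qquad \sigma(M)=\sup_{[g]}Y[g],\tag{0.1}$$
where $R$ is the scalar curvature. Let $M=S^3/\Gamma$, with metric $g_o$ of curvature $1$ and volume $v_o=2\pi^2/|\Gamma|$. Then
$$\sigma_o:=Y[g_o]=6v_o^{2/3}=|\Gamma|^{-2/3}\sigma(S^3).\tag{0.2}$$

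Schoen [Sc] conjectured that $\sigma(M)=\sigma_o$, and Bray and Neves [BN] proved this for $\mathbb{RP}^3$. Two recent preprints obtain the sharp bound from Poincaré–Einstein fillings. Loren [Lo] treats spherical space forms. Mazurowski, Wang, Yao and Zhou [MWYZ] treat lens spaces, including the case of equality.

This leaves the stability problem: what does a conformal class look like when $Y$ is close to $\sigma_o$? For $S^3$ the problem was studied by Mazurowski and Yao [MY], using the fact that the Sobolev constant is then almost Euclidean. This fact is not available on a quotient, and for $|\Gamma|\ge3$ we know of no earlier result, even without a rate.

**Theorem A.** *Let $M=S^3/\Gamma$ with $|\Gamma|\ge3$. For every $\varepsilon>0$ there are $\delta_o>0$ and $C<\infty$, depending only on $\varepsilon$ and $M$, with the following property. Suppose $0<\delta\le\delta_o$ and*
$$Y[g_*]>\sigma_o-\delta.\tag{0.3}$$
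*Then there are a metric $g\in[g_*]$ of positive scalar curvature, a compact domain $\Omega\subset M$ with smooth boundary, and a smooth embedding $\Psi:\Omega\to M$, such that*
$$e^{-\varepsilon}g_o\le\Psi^*g\le e^{\varepsilon}g_o\quad\text{on }\Omega,\tag{0.4}$$
$$\operatorname{area}_{g_o}\partial\Omega\le C\delta^2,\qquad \operatorname{vol}_{g_o}(M\setminus\Omega)\le C\delta^3.\tag{0.5}$$

Some comments on the statement are in order. No bound on curvature, diameter or injectivity radius is assumed. The area estimate is the essential part of (0.5). The volume estimate alone could be achieved in any positive class, by cutting $(M,g_o)$ into tiny cubes.

An excised set is to be expected. By Kobayashi's construction [Ko], any conformal 3-sphere with $Y>\sigma_o$ can be attached to $(M,g_o)$ at arbitrarily small cost in $Y$. The form of the conclusion is the one proposed by Huisken and Ilmanen [HI] for the positive mass theorem, and established in that setting by Dong and Song [DS].

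The proof rests on the main idea of Anderson's paper [An1]. There a metric is given a *potential function* $u$, defined globally by an adjoint linear equation. The pair $(g,u)$ solves a rigid system, up to an error which is bounded in $L^2$. In dimension 3 such an error disappears under blow-up. Hence the metric can degenerate only near the zero level of $u$, and one can descend from the top level through arbitrarily many scales, with geometrically decaying errors.

In [An1] the rigid system is the static vacuum Einstein system. Here it is the shrinking soliton equation, and $u$ solves Perelman's conjugate heat equation on the Ricci flow through singularities. There are three steps.

1. The flow must be started from the right metric in the conformal class. We find this metric in §3 by a fixed point argument. For this choice, the squared $L^2$ error over the whole flow is $O(\delta)$.
2. Anderson's argument then shows that the flow is nearly round at a time of order $\delta$ (§4). A descent carries this back to a time of order $\delta^2$ (§5.2).
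3. On the remaining time interval the flow may be very singular. An integral estimate on that interval produces $\Omega$ (§5.1).

Conjugate heat kernels on singular Ricci flows, and Perelman's Harnack inequality for them, are due to Lai [La]. We include proofs of the variants we need. Weighted $L^2$ bounds like Lemma 4.1 appear in Bamler's work [Ba]. The fixed point argument is modelled on Ky Fan's inequality [F], and the truncation in Lemma 5.1 on Boccardo and Gallouët [BG]. We do not use [Lo] or [MWYZ].

## 1. Background Material

Throughout, $M=S^3/\Gamma$ with $|\Gamma|\ge3$, and $\Lambda=\sigma(S^3)$. Since $3^{2/3}>2$, we have $\sigma_o<\Lambda/2$.

### §1.1.

A singular Ricci flow is a 4-manifold $\mathcal M$ with a time function $t$, a vector field $\partial_t$, and metrics $g_t$ on the slices $\mathcal M_t$ which evolve by Ricci flow. The integral curves $x(t)$ of $\partial_t$ are called *worldlines*. The following collects results of Kleiner–Lott [KL1, §1], [KL2] and Bamler–Kleiner [BK1], [BK2, §§1–2].

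**Theorem 1.1.** *Each metric $g$ on $M$ is the initial slice of a unique singular Ricci flow $\mathcal M$. It has the following properties.*

*(a) On each slab $\mathcal M_{[0,T]}$, the function $R$ is proper, bounded below and integrable, and the slices have finite volume. For any $\varepsilon'>0$, each point of the slab where $R$ is large enough is $\varepsilon'$-close in $C^{[1/\varepsilon']}$, after rescaling, to a pointed $\kappa$-solution.*

*(b) In a component of a slice, all but finitely many points have worldlines reaching back to $t=0$. Two time-preserving curves which end in one component lie in a common component at every earlier time.*

*(c) There is $\omega<\infty$ such that for $t<\omega$ exactly one component $C_t$ of $\mathcal M_t$ is a copy of $M$ with finitely many punctures. The other components are punctured 3-spheres. For $t$ near $\omega$ the component $C_t$ is compact, and it converges modulo scaling to $(M,g_o)$ as $t\to\omega$.*

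*(d) If $g_j\to g$ smoothly, there are time-preserving embeddings $\Phi_j$ of an exhaustion of $\mathcal M$ into $\mathcal M^j$, under which the metrics and time vector fields converge smoothly on compact sets.*

*(e) For almost every $t$, the slice $\mathcal M_t$ is compact.*

In (d), the maps $\Phi_j|_{\mathcal M_0}$ subconverge to an isometry of $g$, which extends to $\mathcal M$ by uniqueness. So along a subsequence we may assume $\Phi_j|_{\mathcal M_0}\to\mathrm{id}$.

Compact components evolve by the ordinary Ricci flow. For $t<t'$, the backward flow embeds $C_{t'}$ minus a finite set into $\mathcal M_t$. By van Kampen's theorem the component containing the image is not simply connected, so it is $C_t$.

All our initial metrics have $R>0$. By the maximum principle, $R\ge\min R_g>0$ on $\mathcal M$, and the flow becomes extinct in finite time. By (a),
$$|\nabla^kRm|\le CR^{1+k/2}\quad(k\le10),\qquad|\partial_tR|\le CR^2,\tag{1.1}$$
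and each point has a relatively compact parabolic neighborhood of bounded geometry at the scale $cR^{-1/2}$. Here and in §2 the constants may depend on $\mathcal M$. They are used only qualitatively.

### §1.2.

We say that a metric is *controlled at $x$ at scale $\rho$* if there is a harmonic chart centered at $x$, onto the Euclidean ball of radius $10\rho$, in which
$$\tfrac12\delta_{ij}\le g_{ij}\le2\delta_{ij},\qquad\rho^{1/2}\|\partial^2g_{ij}\|_{L^2}\le1.$$
Regions controlled at a uniform scale subconverge weakly in $L^{2,2}$, and in $C^0$. We use the harmonic radius estimate of [An2, §3], see also [An1, §1.4].

**Theorem 1.2.** *Given $\nu_o>0$ there is $c\in(0,\frac1{20})$ such that the following holds on any closed 3-manifold. Suppose $\rho\int_{B(x,\rho)}|Ric|^2\le1$, and $\operatorname{vol}B(y,s)\ge\nu_os^3$ whenever $d(x,y)+s\le\rho$. Then the metric is controlled at $x$ at scale $c\rho$.*

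We also need a standard smoothing estimate, cf. [Ya].

**Lemma 1.3.** *Let a closed 3-manifold be controlled at scale $\rho$ at every point, with $\rho\int|Ric|^2\le1$. Then its Ricci flow is smooth on $[0,c\rho^2]$ and satisfies $|Ric|\le C\rho^{-1/2}t^{-3/4}$, with absolute constants.*

*Proof.* Take $\rho=1$. As long as $\frac12g_0\le g_t\le2g_0$, the Sobolev embedding $L^{1,2}\subset L^6$ holds uniformly. The function $q=|Ric|$ satisfies $(\partial_t-\Delta)q\le Cq^2$ weakly. Since $\int q^3\le\|q\|_2^{3/2}\|q\|_6^{3/2}$, the quantity $y=\int q^2$ obeys $y'\le C(y+y^3)$. So $y\le2$ for a definite time. As $2>3/2$, Moser iteration gives $q\le Ct^{-3/4}$. This is integrable in $t$, so the bound on $g_t$ persists for a definite time. ∎

## 2. The Potential Function

Let $\mathcal M$ be the flow of a metric with $R>0$. Put $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$.

**Lemma 2.1.** *There are $A,c>0$ such that $\Box^*(1/R)\ge c$ wherever $R\ge A$.*

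*Proof.* Since $\Box R=2|Ric|^2$,
$$\Box^*\frac1R=\frac2{R^2}\Big(\partial_tR-\frac{|\nabla R|^2}R\Big)+\Big(1-\frac{2|Ric|^2}{R^2}\Big).\tag{2.1}$$
This is a scale-invariant function of the 4-jet of $g_t$.

On a $\kappa$-solution we have $0\le Ric\le\frac12Rg$. So the second term is non-negative, and it is positive if the sectional curvature is positive. Hamilton's Harnack inequality [H2] reads $\partial_tR+2\langle\nabla R,X\rangle+2Ric(X,X)\ge0$. With $X=-\nabla R/R$ it shows that the first term is non-negative. If the sectional curvature is not positive, the solution is locally a round cylinder, and the first term equals $2$.

Thus (2.1) is positive on every $\kappa$-solution. Apart from the round quotients, on which (2.1) is a fixed constant, pointed $\kappa$-solutions form a compact set modulo scaling [P1, §11], [P2, §1]. The lemma follows from Theorem 1.1(a). ∎

Fix a smooth $\chi\ge0$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The functions $\chi_k=\chi(R/k)$ have compact support, and by (1.1)
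$$|\Box\chi_k|+|\nabla\chi_k|^2\le CR\,1_{\{R\ge k\}}\longrightarrow0\quad\text{in }L^1(\mathcal M).\tag{2.2}$$

**Lemma 2.2.** *Let $h$ be smooth and bounded on $\mathcal M_{[a,b]}$. Suppose $\Box^*h\le e-p$, where $e,p\ge0$ and $e$ is integrable. Then*
$$\int_{\mathcal M_a}h+\iint p\le\int_{\mathcal M_b}h+\iint e,\qquad\int_{\mathcal M_a}h_+\le\int_{\mathcal M_b}h_++\iint e.$$

*Proof.* Integrate $\frac d{dt}\int\chi_kh=\int(h\Box\chi_k-\chi_k\Box^*h)$ and use (2.2). For the second inequality, note that $\Box^*h_+\le e$ weakly. ∎

**Proposition 2.3.** *Let $u_T\ge0$ be smooth with compact support in $\mathcal M_T$, and $\int u_T=1$. There is a unique bounded solution of $\Box^*u=0$ on $\mathcal M_{[0,T]}$ with final value $u_T$. It satisfies*
$$u\ge0,\qquad\int_{\mathcal M_t}u=1,\qquad|\nabla^ku|\le CR^{k/2-1}\quad(k=0,1,2).\tag{2.3}$$
*If $u_T$ is supported in $C_T$, then $\{u>0\}\cap\mathcal M_t=C_t$ for $t<T$.*

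*Proof.* Enlarge $A$ so that $R\le A$ on the support of $u_T$. By Lemma 2.1, $(\sup u_T)\min(1,A/R)$ is a supersolution.

Fix a large $k$. By (1.1), we can divide $[0,T]$ into intervals so short that, over each of them, $\{R\le k\}$ lies in a smooth compact domain which is a union of worldlines. Solve the Dirichlet problem on these domains one after another, backward in time, extending by zero at each step. The result lies between $0$ and the supersolution, and solves the equation on $\{R<k\}$. By interior estimates it subconverges as $k\to\infty$. The derivative bounds follow from parabolic estimates at the scale $R^{-1/2}$.

Lemma 2.2 applied to $\pm u$ gives $\int u=1$. If $h$ is the difference of two bounded solutions, then $\Box^*h^2=-2|\nabla h|^2-Rh^2\le0$, so $h=0$ by the same lemma.

By construction, $u$ vanishes at any point which cannot be joined to the support of $u_T$ by a time-preserving curve. The last claim follows from Theorem 1.1(b) and the strong maximum principle. ∎

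Let $\tau=\tau_o-t$ with $\tau_o>T$. Where $u>0$, write $u=e^{-f}$ and
$$S=Ric+D^2f-\frac g{2\tau},\qquad w=\tau(2\Delta f-|\nabla f|^2+R)+f-\tfrac32\log\tau.$$
On each slice put
$$F=\int\big(4|\nabla\sqrt u|^2+Ru\big),\qquad W=\tau F+\int fu-\tfrac32\log\tau.$$

**Proposition 2.4.** *Suppose $u_T=\phi^2$, with $\phi$ smooth and compactly supported. Then*
$$W(0)+\iint_{\{u>0\}}2\tau|S|^2u\le W(T).\tag{2.4}$$
*If $C_T$ is compact, and $u_T$ is constant on $C_T$ and zero elsewhere, then also $w\le\max_{C_T}w$ on $\{u>0\}$.*

*Proof.* We have $wu=H(u)$, where
$$H(u)=\tau\big(-2\Delta u+|\nabla u|^2/u+Ru\big)-u\log u-\tfrac32u\log\tau.$$
For positive solutions, Perelman's identity [P1, §9] is $\Box^*H(u)=-2\tau|S|^2u$.

To deal with the zeros of $u$, let $\psi=e^{-Bt}/R$ and $\xi=\Box^*\psi$. For large $B$, Lemma 2.1 and (1.1) give $c\le\xi\le C$ and $|\nabla\xi|^2+|\Delta\xi|\le CR$. For $0<\lambda<1$ put $u_\lambda=u+\lambda\psi$. By (2.3), $H(u_\lambda)$ is bounded.

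Since $\Box^*u_\lambda=\lambda\xi$, Perelman's identity acquires one extra term, the linearization of $H$ in the direction $\lambda\xi$. This term is
$$\lambda\tau\Big(-2\Delta\xi+\frac{2\langle\nabla u_\lambda,\nabla\xi\rangle}{u_\lambda}-\xi\frac{|\nabla u_\lambda|^2}{u_\lambda^2}+R\xi\Big)-\lambda\xi\big(\log u_\lambda+1+\tfrac32\log\tau\big).$$
The two gradient terms sum to at most $|\nabla\xi|^2/\xi$, and $u_\lambda\ge\lambda\psi$. Hence
$$\Box^*H(u_\lambda)\le-2\tau|S_\lambda|^2u_\lambda+C\lambda(R+|\log\lambda|),$$
where $S_\lambda$ is formed from $u_\lambda$. The last term tends to $0$ in $L^1$.

At time $T$ we have $|\nabla u_\lambda|^2/u_\lambda\le4|\nabla\phi|^2+C\lambda$, so $\limsup\int H(u_\lambda)\le W(T)$. At time $0$ we have $u>0$, so $\int H(u_\lambda)\to W(0)$. Lemma 2.2 and Fatou's lemma give (2.4).

For the last claim, apply the second part of Lemma 2.2 to $H(u_\lambda)-(\max_{C_T}w)u_\lambda$. Its positive part on $\mathcal M_T$ tends to zero uniformly as $\lambda\to0$. ∎

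Put $\ell(y)=\frac32+\frac32\log\frac{2y}3$. Minimizing in $\tau$ and then using Jensen's inequality, we find
$$W\ge\ell\Big(F\exp\tfrac23\int fu\Big)\ge\ell\big(F/\|\sqrt u\|_6^2\big).\tag{2.5}$$
The first inequality is an equality when $\tau=3/(2F)$.

**Corollary 2.5.** *If the initial metric has $Y\ge\sigma_o/2$, then on every slice, and for every smooth compactly supported $\phi$,*
$$\int(4|\nabla\phi|^2+R\phi^2)\ge\frac{\sigma_o}4(\operatorname{vol}\operatorname{supp}\phi)^{-2/3}\int\phi^2.\tag{2.6}$$

*Proof.* Normalize $\int\phi^2=1$. Apply (2.4) with final value $\phi^2$, and with $\tau=3/(2F)$ at the final time. At time $0$ we have $R>0$, so $F\ge\frac12Y\|\sqrt u\|_6^2$. Now use (2.5) at both ends, together with $\int fu\le\log\operatorname{vol}\operatorname{supp}\phi$ at the final time. ∎

The potential we shall use starts from a nearly round slice.

**Proposition 2.6.** *Let $g_a$ be a family of metrics with $R>0$, continuous in $C^\infty$ and parametrized by a compact metric space. Let $\delta>0$. For each $a$ there are $T<\omega$, $\tau_o\in(T,2T]$, and a solution $u_a$ as in Proposition 2.3, with $\{u_a>0\}=\bigcup_{t\le T} C_t$, such that*
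$$w\le\ell(\sigma_o)+\tfrac32\delta,\qquad W(0)+\iint2\tau|S|^2u_a\le\ell(\sigma_o)+\tfrac32\delta.\tag{2.7}$$
*Moreover $u_a(\cdot,0)\in C^\infty(M)$ depends continuously on $a$.*

*Proof.* Call $t$ *late* if $C_t$ is compact and has sectional curvatures in $[k,(1+\delta)k]$, for some $k\ge1/(4t)$. The constants in Hamilton's pinching and gradient estimates for $Ric>0$ [H1] are locally uniform in the initial metric. So by Theorem 1.1(c),(d), each parameter has a neighborhood and a time $T_i$ such that, throughout the neighborhood, $T_i<\omega$ and all times in $[T_i,\omega)$ are late. Averaging the $T_i$ with a partition of unity gives a continuous choice of late time $T=T(a)$.

Let $u_T=1/\operatorname{vol}C_T$ on $C_T$, and $u_T=0$ elsewhere. Let $\tau_o=T+1/(4k)$. Bishop's theorem gives $\operatorname{vol}C_T\le v_ok^{-3/2}$. So on $C_T$,
$$w=\frac R{4k}+\log\operatorname{vol}C_T+\tfrac32\log4k\le\tfrac32(1+\delta)+\log8v_o=\ell(\sigma_o)+\tfrac32\delta.$$
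Proposition 2.4 now gives (2.7).

Suppose $a_j\to a$. For $t$ near $T(a)$, the map $\Phi_j$ carries $C_t$ onto the corresponding component of $\mathcal M^j_t$. The functions $u_{a_j}\circ\Phi_j$ are uniformly bounded and have locally constant final values. By parabolic estimates up to the final time, they subconverge locally smoothly to a bounded solution with the same final value as $u_a$. By uniqueness, the limit is $u_a$. ∎

## 3. Choice of the Conformal Factor

To use (2.7) we need $W(0)\ge\ell(\sigma_o)-C\delta$. The Yamabe inequality does not give this directly, because its gradient term has coefficient $8$, while that of $F$ has coefficient $4$. We recover the loss by adapting the initial metric to its own potential.

Let $Y=Y[g_*]>0$. With respect to $g_*$, put
$$Q(b)=\int(8|\nabla b|^2+Rb^2),\qquad V_\varphi=R-8\Delta\varphi-8|\nabla\varphi|^2,\qquad J(\varphi,b)=\tfrac12Q(b)+\tfrac12\int V_\varphi b^2.$$
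The metric $e^{4\varphi}g_*$ has scalar curvature $e^{-4\varphi}V_\varphi$. Since $V_\varphi$ is concave in $\varphi$, the set $\mathcal P=\{\varphi\in C^\infty(M):V_\varphi>0\}$ is convex, and $J$ is concave in $\varphi$.

If $u$ is a positive density for $e^{4\varphi}g_*$ and $b=e^\varphi\sqrt u$, conformal covariance gives
$$F=J(\varphi,b),\qquad\|\sqrt u\|_6=\|b\|_6.\tag{3.1}$$
Here the left sides refer to $e^{4\varphi}g_*$, and the right sides to $g_*$.

**Lemma 3.1.** *If $0<y<\min(Y,\Lambda/2)$, there are $\varphi_1,\dots,\varphi_m\in\mathcal P$ such that $\max_iJ(\varphi_i,b)>y\|b\|_6^2$ for every non-zero $b\in L^{1,2}$.*

*Proof.* Given a smooth $\beta>0$, let $e^\varphi$ be the first eigenfunction of the problem $(-8\Delta+R)e^\varphi=\lambda\beta^4e^\varphi$. Then $V_\varphi=\lambda\beta^4$, and Hölder's inequality gives $\lambda\ge Y\|\beta\|_6^{-4}$. Letting $\beta\to|b|$ in $L^6$, we obtain
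$$\sup_{\varphi\in\mathcal P}J(\varphi,b)\ge Y\|b\|_6^2.\tag{3.2}$$

Let $\{\varphi_i\}$ be a dense sequence in $\mathcal P$. If the lemma fails, there are $b_k$ with $\|b_k\|_6=1$ and $J(\varphi_i,b_k)\le y$ for $i\le k$. Then $Q(b_k)\le2y$, so a subsequence converges weakly in $L^{1,2}$, strongly in $L^2$ and almost everywhere, to some $b$.

Put $\mu=\int b^6$. The Brezis–Lieb lemma [BL] gives $\int(b_k-b)^6\to1-\mu$. Aubin's sharp Sobolev inequality [Au] then gives
$$\liminf\,8\int|\nabla(b_k-b)|^2\ge\Lambda(1-\mu)^{1/3}.$$
Also $J(\varphi_i,b_k)=J(\varphi_i,b)+4\int|\nabla(b_k-b)|^2+o(1)$. Let $k\to\infty$, take the supremum over $i$, and use (3.2). This yields
$$y\ge Y\mu^{1/3}+\tfrac12\Lambda(1-\mu)^{1/3}\ge\min(Y,\Lambda/2),$$
a contradiction. ∎

**Theorem 3.2.** *Let $0<y<\min(Y,\Lambda/2)$ and $\delta>0$. There is $g\in[g_*]$ with $R>0$ whose flow carries a potential as in Proposition 2.6 with $W(0)\ge\ell(y)$.*

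*Proof.* For $a$ in the standard simplex of $\mathbb R^m$, let $\varphi_a=\sum a_i\varphi_i$ and $g_a=e^{4\varphi_a}g_*$. Apply Proposition 2.6 to this family, and set $b_a=e^{\varphi_a}\sqrt{u_a(\cdot,0)}$. The functions
$$\theta_i(a)=\big(J(\varphi_i,b_a)-y\|b_a\|_6^2\big)_+$$
are continuous, and by Lemma 3.1 their sum is positive. By Brouwer's theorem, the map $a\mapsto\theta(a)/\sum_i\theta_i(a)$ has a fixed point. At this point $a_i>0$ implies $\theta_i(a)>0$, so by concavity
$$J(\varphi_a,b_a)\ge\sum a_iJ(\varphi_i,b_a)>y\|b_a\|_6^2.$$
Now use (3.1) and (2.5). ∎

## 4. Global Estimates and Non-Degeneration

Assume (0.3), with $\delta\le\sigma_o/2$. Let $g$ and $u$ be given by Theorem 3.2 with $y=\sigma_o-\delta$. Rescale so that $\tau_o=\frac14$. Then $T\ge\frac18$, and from now on we consider only times $t\le\frac18$. The estimates (2.6) and (2.7) are scale invariant. They give
$$\int_0^{1/8}\eta(t)^2dt\le C\delta,\qquad\text{where }\eta(t)^2=\int_{C_t}|S|^2u.\tag{4.1}$$
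In this section all constants depend only on $M$.

The next lemma plays the role of the identity [An1, (2.18)].

**Lemma 4.1.** *On a closed 3-manifold, any positive function $u=e^{-f}$ satisfies*
$$E:=\int(|Ric|^2+|D^2f|^2+|\nabla f|^4)u\le C\int|Ric+D^2f|^2u.$$

*Proof.* Let $B=Ric+D^2f$, and let $\|\cdot\|$ be the norm of $L^2(u\,dV)$. The Bianchi identity gives
$$\operatorname{div}B-d\operatorname{tr}B=Ric(\nabla f)-\tfrac12dR=-u^{-1}\operatorname{div}(u\,Ric).$$
Pair this with $u\nabla f=-\nabla u$ and integrate by parts:
$$\int\langle Ric,D^2f\rangle u=\int\langle B,D^2u-\Delta u\cdot g\rangle.$$
Next, $\int|\nabla f|^4u=\int\big(|\nabla f|^2\Delta f+2D^2f(\nabla f,\nabla f)\big)u$, so that $\||\nabla f|^2\|\le4\|D^2f\|$. Since $|D^2u|\le(|D^2f|+|\nabla f|^2)u$, we obtain
$$\|Ric\|^2+\|D^2f\|^2\le\|B\|^2+C\|B\|\,\|D^2f\|.$$
The result follows. ∎

Whenever $C_t$ is compact, we therefore have $E(t)\le C(1+\eta(t)^2)$. By Theorem 1.1(e) and (4.1),
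$$\int_0^{t}\!\!\int|Ric|^2u\le C(\delta+t).\tag{4.2}$$

We now show that degeneration can occur only near the zero level of $u$. This is the counterpart of [An1, Theorem 3.3].

**Proposition 4.2.** *Suppose $C_t$ is compact and $E(t)\le E$. Then at each $x\in C_t$ the metric is controlled at scale $c\,u(x)/E$, and $|u/u(x)-1|\le\frac1{10}$ on the corresponding chart.*

*Proof.* Let $c_1\le\frac12$ be small. Let $\rho\le c_1u(x)/E$ be the largest radius such that $|u/u(x)-1|\le\frac1{10}$ on $B(x,\rho)$. Then $\rho\int_{B(x,\rho)}|Ric|^2\le1$.

Suppose $d(x,y)+s\le\rho$, and put $\nu(s)=s^{-3}\operatorname{vol}B(y,s)$. Apply (2.6) to a cutoff supported in $B(y,s)$ and equal to $1$ on $B(y,s/2)$. Estimating $\int R$ by the Cauchy–Schwarz inequality, we get
$$\nu(s/2)\le C\big(\nu(s)^{5/3}+\nu(s)^{7/6}\big).$$
If $\nu(s)$ were below a certain $\nu_o>0$, iteration would give $\nu(2^{-i}s)\to0$, which is impossible. So Theorem 1.2 applies. The metric is controlled at each $y\in B(x,\rho)$ at scale $c(\rho-d(x,y))$.

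We have $\int|\nabla u^{1/4}|^4\le E$. By Morrey's inequality, $u^{1/4}$ oscillates by at most $C(Es)^{1/4}$ on a chart of scale $s$. A minimizing geodesic from $x$ is covered by a chain of such charts whose scales decrease geometrically. Therefore, on $B(x,\rho)$,
$$|u^{1/4}-u(x)^{1/4}|\le C(E\rho)^{1/4}\le Cc_1^{1/4}u(x)^{1/4}.$$
For small $c_1$ this gives $|u/u(x)-1|\le\frac1{20}$. By maximality, $\rho=c_1u(x)/E$. ∎

**Definition 4.3.** A time $t$ is *$\varepsilon$-round* if $C_t$ is compact, $f\le\log v_o+\varepsilon$ on $C_t$, and there is a diffeomorphism $\psi:M\to C_t$ with $e^{-\varepsilon}g_o\le\psi^*g_t\le e^\varepsilon g_o$.

**Theorem 4.4.** *For every $\varepsilon>0$ there is $\eta_o>0$ such that, if $C_t$ is compact and $t,\delta,\eta(t)\le\eta_o$, then $t$ is $\varepsilon$-round.*

*Proof.* Consider a sequence of such slices $(X_j,g_j,f_j)$, possibly from different flows, with $t_j,\delta_j,\eta_j\to0$. It suffices to show that a subsequence converges in $C^0$ to $(M,g_o,\log v_o)$.

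**Step I.** The energies $E_j$ are bounded. Since $\int u_j=1$, Proposition 4.2 shows that $u_j\le C$. Integrating $w\le C$ against $u_j$, and using $F>0$, gives $\int f_ju_j\le C$. So there are base points $x_j$ with $f_j(x_j)\le C$.

Pass to a subsequence such that $\sup_{B(x_j,\rho)}f_j$ has a limit, possibly infinite, for each rational $\rho$. Let $\rho_*$ be the supremum of the radii for which the limit is finite. By Proposition 4.2, $\rho_*>0$. Moreover $(g_j,f_j)$ subconverges on the balls of radius less than $\rho_*$, weakly in $L^{2,2}$ and in $C^0$. The limit satisfies
$$Ric+D^2f=2g,\qquad R\ge0,\qquad w\le\ell(\sigma_o),\qquad\int e^{-f}\le1.\tag{4.3}$$

**Step II.** The identity $u\,dw=2\tau\operatorname{div}(uS)$ passes to the limit weakly, so $w$ is constant there. Since $R+\Delta f=6$, it follows that for some constant $c_2$,
$$R+|\nabla f|^2=4(f+c_2),\qquad\Delta f=6+|\nabla f|^2-4(f+c_2).$$
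The second equation and (4.3) give smoothness, by elliptic regularity in harmonic coordinates. The first shows that $\sqrt{f+c_2}$ is 1-Lipschitz.

If $\rho_*$ were finite, $f$ would therefore be bounded on the whole limit. Proposition 4.2 would then bound $f_j$ on a ball of radius larger than $\rho_*$, which is impossible. Hence the limit is a complete shrinking soliton.

**Step III.** A complete three-dimensional shrinking soliton is a round space form, the Gaussian $\mathbb R^3$, the cylinder $S^2\times\mathbb R$, or a quotient of the cylinder of order two [CCZ]. On such a soliton,
$$w=\log\Theta-\log\int e^{-f}+3+\tfrac32\log4\pi,$$
where $\Theta$ is the Gaussian density [CHI]. In the non-compact cases $\Theta$ is $1$, $2/e$ or $1/e$. For $(M,g_o)$ it is
$$\Theta_o=2\sqrt\pi\,e^{-3/2}/|\Gamma|<0.27<1/e.$$
The last two conditions in (4.3) give $\Theta\le\Theta_o$. So the limit is compact, with curvature $1$ and with $f$ constant.

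It is thus the limit of all of $X_j$, so it is diffeomorphic to $M$ and $\int e^{-f}=1$. Diffeomorphic spherical space forms are isometric, and the result follows. ∎

## 5. The Descent

Fix $\varepsilon\le10^{-3}$. Constants now depend only on $M$ and $\varepsilon$. Put $q=|Ric|$, which is smooth and positive because $R>0$.

### §5.1.

Since $\partial_tf=-\Delta f+|\nabla f|^2-R$, the bound on $w$ in (2.7) reads
$$\tau(-2\partial_tf+|\nabla f|^2-R)+f\le C.$$
Hence $-\partial_tf\le q+C$ wherever $f\ge\log v_o$. Along a worldline through a point of $C_{t'}$, and for $t\le t'$, we get
$$f(x(t))\le\max\{f(x(t')),\log v_o\}+\int_t^{t'}q+Ct'.\tag{5.1}$$
Along the same worldline, $g_t$ and $g_{t'}$ differ by a factor of at most $\exp(2\int_t^{t'}q)$. So it suffices to control $\int q\,dt$.

**Lemma 5.1.** *For $t_1\le\frac18$,*
$$\int_0^{t_1}\!\!\int\frac{t|\nabla q|^2}{(1+tq)^2}\,u\le C(\delta+t_1).$$

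*Proof.* Let $G=q-t^{-1}\log(1+tq)$. Then $0\le G\le q$, $G=0$ at $t=0$, and
$$0\le\frac{\partial G}{\partial q}\le1,\qquad\frac{\partial^2G}{\partial q^2}=\frac t{(1+tq)^2},\qquad\frac{\partial G}{\partial t}\le\frac{q^2}2.$$
Since $\Box q\le Cq^2$ with an absolute constant,
$$\Box G\le Cq^2-\frac{t|\nabla q|^2}{(1+tq)^2}.$$
Now $\frac d{dt}\int\chi_kGu=\int u\,\Box(\chi_kG)$. By (1.1) and (2.3), the terms in which $\chi_k$ is differentiated are bounded by a multiple of $R\,1_{\{R\ge k\}}$, and so tend to $0$ in $L^1$. Integrate over $[0,t_1]$, let $k\to\infty$, and use (4.2). ∎

**Proposition 5.2.** *There is $c>0$ such that, if $t_1\le c$ is $\varepsilon$-round, then there is a compact domain $\Omega\subset C_{t_1}$ with smooth boundary and*
$$\operatorname{area}\partial\Omega\le C\sqrt{t_1}\,(\delta+t_1),\qquad\operatorname{vol}(C_{t_1}\setminus\Omega)\le Ct_1(\delta+t_1).\tag{5.2}$$
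*The worldlines through $\Omega$ reach $t=0$. Along them $\int_0^{t_1}q\,dt\le6\varepsilon$ and $u\ge0.9/v_o$.*

*Proof.* Let $k(t)=\varepsilon/\sqrt{tt_1}$, so that $\int_0^{t_1}k=2\varepsilon$. Choose a smooth $\zeta$ with $\zeta=0$ on $(-\infty,1]$, $0\le\zeta'\le1$ and $\zeta(s)\ge s-2$. Away from the finite set of Theorem 1.1(b), define on $C_{t_1}$
$$D(x)=\int_0^{t_1}k(t)\,\zeta\Big(\frac{q(x(t))}{k(t)}\Big)dt.$$
This function is smooth, and
$$D\le\int_0^{t_1}q\,dt\le D+4\varepsilon.$$

Consider the worldlines through $\{D\le2\varepsilon\}$. By (1.1), $|\partial_t\log R|$ is bounded by a multiple of $q$, so $R$ is bounded on their union. Since $R$ is proper, $\{D\le2\varepsilon\}$ is compact. Along these worldlines the metrics are uniformly equivalent, and (5.1) gives $u\ge0.9/v_o$ if $c$ is small. Therefore
$$\int_{\{D\le2\varepsilon\}}|\nabla D|\le C\int_0^{t_1}\!\!\int_{\{q>k\}}|\nabla q|\,u.$$
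Where $q>k$ we have $1/t\le t_1q^2/\varepsilon^2$, and hence $(1+tq)^2/t\le Ct_1q^2$. The Cauchy–Schwarz inequality, Lemma 5.1 and (4.2) now give
$$\int_{\{D\le2\varepsilon\}}|\nabla D|\le C\sqrt{t_1}\,(\delta+t_1).$$
By the coarea formula and Sard's theorem, there is a regular value $\lambda\in(\varepsilon,2\varepsilon)$ for which $\Omega=\{D\le\lambda\}$ satisfies the area bound.

For all but finitely many $x\notin\Omega$, there is a time $t_x$ with $\int_{t_x}^{t_1}q=\varepsilon$. Then $\int_{t_x}^{t_1}q^2\ge\varepsilon^2/t_1$. On this part of the worldline the metrics are again uniformly equivalent, and $u$ is bounded below. Integrating over $x$ and using (4.2) gives the volume bound. ∎

### §5.2.

Theorem 4.4 provides a round time of order $\delta$. We now descend to the order $\delta^2$. At a typical time $t\le C\delta$, Proposition 4.2 controls the top levels of $u$ at scale $t/\delta$. This is much larger than the parabolic scale $\sqrt t$, as long as $t\gg\delta^2$.

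**Theorem 5.3.** *If $\delta$ is small enough, there is an $\varepsilon$-round time $t\le C\delta^2$.*

*Proof.* **Step I.** Let $a_j=4^{-j}K\delta$, for $j\ge0$. By (4.1) and Theorem 1.1(e), there are times $s_j\in[a_j,2a_j]$ with $C_{s_j}$ compact and $\eta(s_j)^2\le C\delta/a_j$.

Fix $K$ so large that $\eta(s_0)\le\eta_o(\varepsilon/2)$. For small $\delta$, Theorem 4.4 shows that $s_0$ is $\frac\varepsilon2$-round. For every $j$,
$$E(s_j)\le C\delta/s_j,\qquad2\le s_j/s_{j+1}\le8.$$

Let $L$ be a large number, to be chosen. The constants below do not depend on it. Suppose that $s_j$ is $\varepsilon$-round and that $t:=s_{j+1}\ge L\delta^2$.

**Step II.** We claim that $U=\{x\in C_t:u(x)\ge0.5/v_o\}$ is all of $C_t$.

By Proposition 4.2, the metric is controlled at each point of $U$ at scale $\rho=ct/\delta$, and $u$ varies by at most ten percent on each chart. Apply Proposition 5.2 at time $s_j$, and follow the resulting domain back to time $t$. We obtain $\Omega'\subset C_t$ such that
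$$u\ge0.9/v_o\ \text{ on }\Omega',\qquad\operatorname{vol}\Omega'\ge v_o/2,\qquad\operatorname{area}\partial\Omega'\le C\delta\sqrt t\le CL^{-3/2}\rho^2.$$

Let $\theta(x)$ be the fraction of the volume of $B(x,\rho)$ which lies in $\Omega'$. This is a continuous function. For $x\in U$, the relative isoperimetric inequality in the chart gives
$$\min\{\theta(x),1-\theta(x)\}\,\rho^3\le C\rho\,\operatorname{area}\big(\partial\Omega'\cap B(x,3\rho)\big).\tag{5.3}$$
So for large $L$, the function $\theta$ omits the value $\frac12$ on $U$.

Suppose $U\ne C_t$. Since $C_t$ is connected, each point of $\Omega'$ is joined within $U$ to a point where $u=0.5/v_o$. At such a point $\theta=0$. Hence $\theta<\frac12$ on $\Omega'$. Now sum (5.3) over a maximal $\rho$-separated subset of $\Omega'$. The balls $B(x,3\rho)$ have bounded overlap, so
$$\operatorname{vol}\Omega'\le C\rho\operatorname{area}\partial\Omega'\le Ct^{3/2}.$$
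For small $\delta$ this is false, and the claim follows.

**Step III.** The whole slice is now controlled at scale $\rho$, and $\int_{C_t}|Ric|^2\le2v_oE(t)\le C\delta/t$. We may take the constant $c$ in the definition of $\rho$ so small that Lemma 1.3 applies. Since $\rho^2\ge c^2Lt$, for large $L$ the flow of $C_t$ is smooth until time $s_j\le8t$. Moreover
$$\int_t^{s_j}\sup q\le C\rho^{-1/2}t^{1/4}\le C(\delta^2/t)^{1/4}.$$
Together with (5.1), this shows that if $s_j$ is $\varepsilon_j$-round, with $\varepsilon_j\le\varepsilon$, then $s_{j+1}$ is $\varepsilon_{j+1}$-round, where
$$\varepsilon_{j+1}=\varepsilon_j+C(\delta^2/s_{j+1})^{1/4}+Cs_j.$$

Summed over all $j$ with $s_{j+1}\ge L\delta^2$, these increments are at most $CL^{-1/4}+C\delta$. Choose $L$ large, and then $\delta$ small, so that this is at most $\varepsilon/2$ and $s_0\ge L\delta^2$. By induction, every $s_j\ge L\delta^2$ is $\varepsilon$-round. The last such time is at most $8L\delta^2$. ∎

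*Proof of Theorem A.* Apply Proposition 5.2 at the time $t_1\le C\delta^2$ given by Theorem 5.3. Identify $C_{t_1}$ with $M$ by the diffeomorphism of Definition 4.3. Then (5.2) gives (0.5).

Let $\Psi:\Omega\to\mathcal M_0=(M,g)$ be the map which follows worldlines back to time $0$. It is a smooth embedding. Since $\int q\,dt\le6\varepsilon$ along these worldlines,
$$e^{-13\varepsilon}g_o\le\Psi^*g\le e^{13\varepsilon}g_o.$$
Replacing $\varepsilon$ by $\varepsilon/13$ gives (0.4). ∎

## 6. Remarks on the Hypotheses

**Remark 6.1.** The assumption $|\Gamma|\ge3$ is used in Theorem 1.1(c), in the inequality $\sigma_o<\Lambda/2$, and in Step III of Theorem 4.4. The proof does not cover $\mathbb{RP}^3$. For $S^3$ a statement of this form carries no information, since a small ball in any conformal class is almost conformal to a large spherical cap.

**Remark 6.2.** Theorem 3.2 also gives another proof of the bound $Y\le\sigma_o$ of [Lo] and [MWYZ]. If $Y>\sigma_o$, we could take $y>\sigma_o$ there. Then (2.7) would give $\ell(y)\le\ell(\sigma_o)+\frac32\delta$ for every $\delta>0$, which is impossible.

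**Remark 6.3.** The metric $g$ in Theorem A comes from the fixed point argument, and is not claimed to have constant scalar curvature. The exponents in (0.5) are those suggested by a Schwarzschild neck of mass $m$, as in [An1, §6]. Such a neck has area $16\pi m^2$, and is expected to lower $Y$ by an amount of order $m$. We have not proved that the exponents are optimal.

## References

[An1] M. T. Anderson, Scalar curvature, metric degenerations and the static vacuum Einstein equations on 3-manifolds, I, *Geom. Funct. Anal.* 9 (1999).

[An2] M. T. Anderson, Extrema of curvature functionals on the space of metrics on 3-manifolds, *Calc. Var. PDE* 5 (1997).

[Au] T. Aubin, Problèmes isopérimétriques et espaces de Sobolev, *J. Diff. Geom.* 11 (1976).

[Ba] R. Bamler, Structure theory of non-collapsed limits of Ricci flows, arXiv:2009.03243.

[BK1] R. Bamler and B. Kleiner, Uniqueness and stability of Ricci flow through singularities, *Acta Math.* 228 (2022).

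[BK2] R. Bamler and B. Kleiner, Ricci flow and diffeomorphism groups of 3-manifolds, *J. Amer. Math. Soc.* 36 (2023).

[BG] L. Boccardo and T. Gallouët, Non-linear elliptic and parabolic equations involving measure data, *J. Funct. Anal.* 87 (1989).

[BN] H. Bray and A. Neves, Classification of prime 3-manifolds with σ-invariant greater than $\mathbb{RP}^3$, *Ann. of Math.* 159 (2004).

[BL] H. Brezis and E. Lieb, A relation between pointwise convergence of functions and convergence of functionals, *Proc. Amer. Math. Soc.* 88 (1983).

[CCZ] H.-D. Cao, B.-L. Chen and X.-P. Zhu, Recent developments on Hamilton's Ricci flow, *Surveys in Diff. Geom.* XII (2008).

[CHI] H.-D. Cao, R. Hamilton and T. Ilmanen, Gaussian densities and stability for some Ricci solitons, arXiv:math/0404165.

[DS] C. Dong and A. Song, Stability of Euclidean 3-space for the positive mass theorem, *Invent. Math.* 239 (2025).

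[F] K. Fan, A minimax inequality and applications, in *Inequalities III*, Academic Press (1972).

[H1] R. Hamilton, Three-manifolds with positive Ricci curvature, *J. Diff. Geom.* 17 (1982).

[H2] R. Hamilton, The Harnack estimate for the Ricci flow, *J. Diff. Geom.* 37 (1993).

[HI] G. Huisken and T. Ilmanen, The inverse mean curvature flow and the Riemannian Penrose inequality, *J. Diff. Geom.* 59 (2001).

[KL1] B. Kleiner and J. Lott, Singular Ricci flows I, *Acta Math.* 219 (2017).

[KL2] B. Kleiner and J. Lott, Singular Ricci flows II, in *Geometric Analysis*, Progr. Math. 333 (2020).

[Ko] O. Kobayashi, Scalar curvature of a metric with unit volume, *Math. Ann.* 279 (1987).

[La] Y. Lai, Producing 3D Ricci flows with nonnegative Ricci curvature via singular Ricci flows, *Geom. Topol.* 25 (2021).

[Lo] J. Loren, Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincaré–Einstein compactness, arXiv:2610.18793.

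[MWYZ] L. Mazurowski, T. Wang, X. Yao and X. Zhou, A Poincaré–Einstein Liouville theorem and the Yamabe invariant of lens spaces, arXiv:2611.08957.

[MY] L. Mazurowski and X. Yao, On the stability of the Yamabe invariant of $S^3$, preprint (2024).

[P1] G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

[P2] G. Perelman, Ricci flow with surgery on three-manifolds, arXiv:math/0303109.

[Sc] R. Schoen, Variational theory for the total scalar curvature functional for Riemannian metrics and related topics, *Lecture Notes in Math.* 1365 (1989).

[Ya] D. Yang, Convergence of Riemannian manifolds with integral bounds on curvature I, *Ann. Sci. École Norm. Sup.* 25 (1992).
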